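\documentclass[reqno]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\n}{\mathbf{n}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{conditions}[thm]{Periodicity Conditions}
\newtheorem*{thm*}{Theorem}
\newtheorem*{cor*}{Corollary}
\numberwithin{equation}{section}

\title{Floating Bodies in the Plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the plane convex bodies that float in equilibrium in every position, the subject of the two-dimensional form of Ulam's problem in the Scottish Book. We prove the following.
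\begin{enumerate}
\item For each positive integer $\ell$ there is an open dense set of densities each of which admits an $\ell$-parameter family of such bodies. They are real-analytic, no two are similar, and none has a symmetry.
\item A residual set of densities admits infinite-dimensional families of smooth bodies of this kind, arbitrarily close to the disc. For almost every density, on the other hand, the disc is isolated.
\end{enumerate}
The bodies are built from hyperelliptic spectral curves, and the work lies in solving {\bf periodicity conditions} in every genus.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Plane convex bodies that float in equilibrium in every position are far more plentiful than the known examples suggest. We show that for a generic density, in the sense of Baire, they occur in infinite-dimensional families and need have no symmetry. We encode the boundary of a body by a hyperelliptic curve, and so replace the hydrostatic problem by conditions on the periods of two abelian integrals. These we solve by the method that Carberry \cite{Carberry}, building on Ercolani, Kn\"orrer and Trubowitz \cite{EKT}, used to find families of minimal tori in $S^3$ of every dimension. One shows that a period map between spaces of equal dimension has invertible differential, and raises the genus by opening a node placed far from the existing branch points.

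Ulam asked whether a homogeneous solid that floats in every position must be a ball \cite[Problem 19]{Scottish}. The plane version concerns a long log of constant cross-section. At density $1/2$ the answer is no. Auerbach \cite{Auerbach} found cross-sections depending on an arbitrary function, and Ryabogin \cite{Ryabogin} found counterexamples in all higher dimensions.

At other densities the plane problem is much stiffer. For example, if the waterline cuts off a third or a quarter of the perimeter then only the disc floats \cite{BMO,Tabachnikov}. Wegner \cite{Wegner03,Wegner07} discovered non-circular solutions and expressed them by elliptic functions; see also \cite{Varkonyi}. His bodies have dihedral symmetry. Apart from discrete choices they depend on one parameter, which changes the density. Bor, Levi, Perline and Tabachnikov \cite{BLPT} related them to integrable curve flows, and centroaffine analogues were constructed in \cite{BBT}.

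The description of the solutions in general has remained open, and to our knowledge Wegner's are the only non-circular convex examples previously found for a density other than $1/2$. This leaves two basic questions. Must such a body be symmetric? Can it be deformed while its density is held fixed? We answer both.

The {\bf genus} $N$ of the spectral curve organises the solutions. Genus zero gives the disc, and genus one is the elliptic case treated by Wegner. A spectral curve of genus $N$ carries an $N$-dimensional real torus of boundary curves, all floating at the same density, and only one direction in this torus is a change of base point. The spectral curves themselves lie on one-parameter {\bf branches}, along which the density varies. Our main result is the following.

\begin{thm*}[\bf{\ref{thm:main}}]
Every branch of genus $N$ is approximated, over some smaller interval of densities, by a branch of genus $N+1$.
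\end{thm*}

Starting from the disc, we obtain two consequences.

\begin{cor*}[\bf{\ref{cor:finite}}]
For each $\ell\ge1$, every density in an open dense subset of $(0,1)$ admits a continuous $\ell$-parameter family of pairwise non-similar floating bodies. Each has real-analytic boundary of positive curvature and trivial symmetry group.
\end{cor*}

\begin{cor*}[\bf{\ref{cor:infinite}}]
Every density in a residual subset of $(0,1)$ admits continuous families of pairwise non-similar floating bodies, parametrised by the Hilbert cube and arbitrarily $C^\infty$-close to the disc. Each has smooth boundary of positive curvature and trivial symmetry group.
\end{cor*}

The word ``residual'' cannot be improved to ``almost every''. Proposition~\ref{prop:isolated} shows that the disc is isolated for almost every density.

Several ingredients come from elsewhere. That a chord of constant length sliding between two curves gives a Darboux transformation is explained in \cite{BLPT}. The theta function formulae are standard in finite-gap theory \cite{BBEIM}, and double points were opened to produce closed space curves in \cite{CI}. We prove invertibility of the period map by an argument of Krichever \cite{BK}, which is related to the isoperiodic deformations of \cite{GS}. Here it reduces invertibility to the statement that two polynomials are coprime, and that statement is easily carried through the induction. The same argument shows that the density is a coordinate on each branch.

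Some questions remain.
\begin{enumerate}
\item Which densities admit a non-circular floating body? Our existence theorems do not decide this for any density named in advance.
\item Is every floating body near the disc, of density other than $1/2$, a limit of bodies of finite spectral genus?
\item Do comparable families exist in higher dimensions, where our method supplies no spectral curve?
\end{enumerate}

Section 2 describes the passage from spectral curves to floating bodies and formulates the periodicity conditions. Section 3 states the main theorem and derives the corollaries. The remaining proofs are in Section 4.

\section{Background: Chords and Spectral Curves}

By a {\bf body} we mean a compact convex set $K\subset\C$ with smooth boundary of positive curvature, scaled to have perimeter $2\pi$. We write $|K|$ for its area, $\gamma(s)$ for its boundary traversed anticlockwise by arclength, and $\kappa(s)$ for the curvature. Two bodies are similar exactly when their curvatures differ by a substitution $s\mapsto\pm s+s_0$.

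We say that $K$ {\bf floats at density $\rho$} if, whenever a line cuts off a part of area $\rho|K|$, the centroids of that part and of $K$ lie on a common perpendicular to the line. This property is unchanged when $\rho$ is replaced by $1-\rho$. The following criterion is classical \cite{Auerbach}. We include a proof in Section~\ref{sec:chord}, since for bodies without symmetry the position of the centroid needs an argument.

\begin{lem}\label{lem:chord}
A body floats at density $\rho$ if and only if there is $\alpha\in(0,2\pi)$ such that $|\gamma(s+\alpha)-\gamma(s)|$ is constant and the arc $\gamma([0,\alpha])$, closed up by its chord, encloses area $\rho|K|$.
\end{lem}

\begin{defn}[Spectral Data]\label{def:data}
Spectral data of genus $N\geq0$ consist of real numbers
\[
x_*<x_0<0<\mu_1<\dots<\mu_N,\qquad \epsilon_1,\dots,\epsilon_N>0,\qquad 0<\alpha<\pi .
\]
Their spectral curve $\Sigma$ is the compact Riemann surface of
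\[
y^2=R(x)=(x-x_0)\prod_{j=1}^N\bigl((x-\mu_j)^2+\epsilon_j\bigr).
\]
\end{defn}

Put $x_j=\mu_j+i\sqrt{\epsilon_j}$. Cut the plane along $(-\infty,x_0]$ and the segments $[\bar x_j,x_j]$, and call the sheet on which $y\sim x^{N+1/2}$ the first sheet. Let $o$ be the point of the first sheet over $x=0$, an let $a_j$ be an anticlockwise loop round $[\bar x_j,x_j]$ on that sheet. With $k=\sqrt x$, the function $1/k$ is a local coordinate at $\infty$. We write $\sigma$ for the hyperelliptic involution and $f^*=f\circ\sigma$. A prime denotes $\partial/\partial x$.

There are unique differentials
\[
dp=\frac{P(x)\,dx}{2y},\qquad dq=\frac{Q(x)\,dx}{(x-x_*)\,y}
\]
with vanishing $a$-periods such that $P$ is a monic polynomial of degree $N$, and $Q$ is a polynomial of degree at most $N$ with $Q(x_*)=(-1)^N\sqrt{-R(x_*)}$. Both polynomials are real, and $dq$ has residues $\pm i$ over $x_*$. The primitives $p,q$ that vanish at $x_0$ are single-valued on the first sheet. Near $\infty$ we have $p=k+O(1/k)$, while $q$ is holomorphic in $1/k$. Since the $a$-periods vanish, $p(x_j)=p(\bar x_j)$ and $q(x_j)=q(\bar x_j)$, so these numbers are real. Set
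\[
r=\alpha p-q.
\]

\begin{conditions}\label{periodicity}
Spectral data are called a {\bf solution} if
\begin{enumerate}
\item $p(0)=1$, and $n_j:=p(x_j)$ is a positive integer for $j=1,\dots,N$;
\item $r(0)=0$, and $r(x_j)\in2\pi\Z$ for $j=1,\dots,N$.
\end{enumerate}
\end{conditions}

The first condition will close the boundary curve and the second will make it float. We call $\n=(n_1,\dots,n_N)$ the vector of frequencies.

Complete the $a_j$ to a canonical homology basis $a_j,b_j$. Let $\omega_1,\dots,\omega_N$ be the holomorphic differentials with $\oint_{a_j}\omega_l=2\pi i\delta_{jl}$, and put $B_{jl}=\oint_{b_j}\omega_l$. Then $\re B$ is negative definite, and
\[
\theta(z)=\sum_{\mathbf m\in\Z^N}\exp\bigl(\tfrac12\mathbf m\cdot B\mathbf m+\mathbf m\cdot z\bigr)
\]
is an even entire function. Let $A$ be the Abel map based at $\infty$. Let $v=A(o)$, computed along the positive imaginary axis, and let $\beta=\re v$. For $\varphi\in\T^N=(\R/2\pi\Z)^N$ set
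\begin{equation}\label{eq:kappa}
\Theta(\varphi)=\theta(\tfrac12\beta+i\varphi),\qquad
\kappa_\varphi(s)=1+4\frac{d}{ds}\arg\Theta(\varphi+s\n).
\end{equation}

\begin{defn}\label{def:regular}
A solution is {\bf regular} if
\begin{enumerate}
\item $Q$ has degree $N$ and no zero in common with $P$;
\item $\re\theta>0$ on $\frac12\beta+i\R^N$ and on $\frac32\beta+i\R^N$;
\item $\kappa_\varphi>0$ for every $\varphi\in\T^N$.
\end{enumerate}
\end{defn}

These are open conditions. Write $\one=(1,\dots,1)$.

\begin{thm}\label{thm:correspondence}
For a regular solution, each $\kappa_\varphi$ is the curvature of a body with real-analytic boundary. This body has area $2\pi p'(0)$ and floats at density
\begin{equation}\label{eq:density}
\rho=\frac{r'(0)}{2\pi p'(0)}.
\end{equation}
The map $\varphi\mapsto\kappa_\varphi$ is injective on $\T^N$, and
\begin{equation}\label{eq:equivariance}
\kappa_\varphi(s+s_0)=\kappa_{\varphi+s_0\n}(s),\qquad
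\kappa_\varphi(-s)=\kappa_{\pi\one-\varphi}(s).
\end{equation}
\end{thm}

A {\bf branch} over an open interval $J$ is a continuous family of regular solutions of fixed genus, parametrised by their density $\rho\in J$. We denote its curvature functions by $\kappa_{\rho,\varphi}$.

In genus zero, take $x_0=-1$ and $x_*=-1/\sin^2(\alpha/2)$. Then
\[
p=\sqrt{x+1},\qquad q=2\arctan\bigl(p\tan(\alpha/2)\bigr),\qquad \theta=1,\qquad
\rho=\frac{\alpha-\sin\alpha}{2\pi}.
\]
Thus the disc gives a branch of genus zero over $(0,1/2)$.

\section{Statement of Results}

We state the main theorem, deduce the corollaries from it, and then outline its proof.

\begin{thm}\label{thm:main}
Suppose given a branch of genus $N\geq0$ over $J$ with frequencies $\n$, an integer $m\ge0$ and a number $\delta>0$. For every sufficiently large integer $n$ there is a branch of genus $N+1$ over an interval $\hat J\subset J$, with frequencies $(\n,n)$, whose curvatures satisfy
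\begin{equation}\label{eq:close}
\|\hat\kappa_{\rho,(\varphi,\varphi_{N+1})}-\kappa_{\rho,\varphi}\|_{C^m}<\delta
\qquad\text{for all }\rho\in\hat J,\ (\varphi,\varphi_{N+1})\in\T^{N+1}.
\end{equation}
\end{thm}

\begin{corollary}\label{cor:finite}
For each $\ell\geq1$ there is an open dense set of densities $\rho\in(0,1)$ with the following property. There is a continuous family of pairwise non-similar bodies, parametrised by $[0,1]^\ell$, all of which float at density $\rho$ and have real-analytic boundary and trivial symmetry group.
\end{corollary}

\begin{proof}
Restrict the genus zero branch to any interval in $(0,1/2)$, and apply Theorem~\ref{thm:main} $\ell+1$ times, choosing $n_2$ prime to $n_1$. We obtain a branch of genus $N=\ell+1$ over a subinterval. The densities on such branches therefore form an open dense subset of $(0,1/2)$, and we add its image under $\rho\mapsto1-\rho$.

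For such a density let $\varphi$ range over the cube
\begin{equation}\label{eq:cube}
\varphi_1=0,\qquad \frac{\pi}{8n_1}\le\varphi_2\le\frac{\pi}{4n_1},\qquad 0\le\varphi_j\le\pi\quad(j\geq3).
\end{equation}
By Theorem~\ref{thm:correspondence}, a similarity between the bodies with parameters $\varphi$ and $\tilde\varphi$ gives either $\tilde\varphi=\varphi+s_0\n$ or $\tilde\varphi=\pi\one-\varphi+s_0\n$ in $\T^N$.

In the second case the first coordinate gives $s_0\in\frac{\pi}{n_1}\Z$. Then $\varphi_2+\tilde\varphi_2\in\frac{\pi}{n_1}\Z$, which \eqref{eq:cube} excludes. In the first case $s_0n_1\in2\pi\Z$, so $\tilde\varphi_2-\varphi_2\in\frac{2\pi}{n_1}\Z$. Hence $\tilde\varphi_2=\varphi_2$ and $s_0n_2\in2\pi\Z$. As $n_1$ and $n_2$ are coprime, $s_0\in2\pi\Z$. So $\tilde\varphi=\varphi$ and the similarity is the identity.
\end{proof}

\begin{corollary}\label{cor:infinite}
There is a residual set of densities $\rho\in(0,1)$ with the following property. For every $m\ge1$ there is a continuous family of pairwise non-similar bodies, parametrised by $[0,1]^{\mathbb N}$, all of which float at density $\rho$, have trivial symmetry group and satisfy $\|\kappa-1\|_{C^m}<1/m$.
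\end{corollary}

\begin{proof}
It is enough to work in $(0,1/2)$ and with one value of $m$, since a countable intersection of residual sets is residual. We construct collections $\mathcal J_N$ of disjoint open intervals, each collection having dense union. Every $J\in\mathcal J_N$ will carry a branch of genus $N$ and a tolerance $\delta(J)>0$. Let $\mathcal J_0$ consist of $(0,1/2)$, with the disc and the tolerance $1/(4m)$.

Given $J\in\mathcal J_N$, consider intervals $\hat J\subset J$ whose closures lie in the domain of a branch of genus $N+1$ as in Theorem~\ref{thm:main}, with \eqref{eq:close} holding in $C^{m+N}$ for $\delta=\delta(J)$. When $N=1$ require also that $n_2$ be prime to $n_1$. Choose a maximal disjoint collection of these intervals, each with one such branch. By the theorem its union is dense in $J$. These collections together form $\mathcal J_{N+1}$.

Give each torus the maximum metric. By injectivity and compactness,
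\[
\eta(\hat J)=\inf\Bigl\{\|\hat\kappa_{\rho,\varphi}-\hat\kappa_{\rho,\tilde\varphi}\|_{C^0}:\ \rho\in\hat J,\ \operatorname{dist}(\varphi,\tilde\varphi)\geq\tfrac1{N+1}\Bigr\}
\]
is positive. Put $\delta(\hat J)=\min\{\delta(J)/2,\ \eta(\hat J)/5\}$.

A residual set of densities $\rho$ lies in nested intervals $J_N\in\mathcal J_N$ for all $N$. For such $\rho$ and $\varphi\in\T^{\mathbb N}$, the genus $N$ curvatures at $(\varphi_1,\dots,\varphi_N)$ converge in $C^\infty$, uniformly in $\varphi$. The limit $\kappa_\varphi$ differs from the $N$th term by at most $2\delta(J_N)$ in $C^m$. In particular $\|\kappa_\varphi-1\|_{C^m}\le1/(2m)$, so $\kappa_\varphi>0$. Closedness of the curve, floating at density $\rho$, and the identities \eqref{eq:equivariance} all pass to the limit.

If $\varphi\neq\tilde\varphi$, then for large $N$ their truncations are at distance at least $1/N$. Hence
\[
\|\kappa_\varphi-\kappa_{\tilde\varphi}\|_{C^0}\geq\eta(J_N)-4\delta(J_N)>0 .
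\]
So $\varphi\mapsto\kappa_\varphi$ is injective. The argument of Corollary~\ref{cor:finite} now applies to the infinite-dimensional cube \eqref{eq:cube}.
\end{proof}

In the opposite direction we have the following.

\begin{prop}\label{prop:isolated}
For almost every $\rho\in(0,1)$ there is $\delta>0$ such that the disc is the only body that floats at density $\rho$ and satisfies $\|\kappa-1\|_{C^2}<\delta$.
\end{prop}

We now outline the proof of Theorem~\ref{thm:main}. For fixed $\alpha$, Conditions~\ref{periodicity} are $2N+2$ equations in $2N+2$ unknowns, and we show that their differential is invertible at every regular solution. We then attach a node at a large real point $\mu$. One of the two new equations fixes $\mu$ in terms of $n$. The other asks that $n\alpha-q(\mu)$ lie in $2\pi\Z$, and for large $n$ this happens, transversally, on any given piece of the branch. The implicit function theorem then opens the node. On the nodal curve $P$ and $Q$ share the zero $\mu$, so regularity is not automatic. It is recovered by showing that these two zeros separate to first order.

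\section{Proofs}

\subsection{The Chord Criterion}\label{sec:chord}

\begin{proof}[Proof of Lemma~\ref{lem:chord}]
Suppose that $K$ floats, and let $c$ be the chord along the waterline. Since the area cut off is constant, the waterline turns instantaneously about the midpoint of $c$. The centroid of the submerged part then traces a curve whose normal is perpendicular to $c$ and whose radius of curvature is $|c|^3/(12\rho|K|)$ (Dupin's theorems). All these normals pass through the centroid of $K$. So the curve is a circle and $|c|$ is constant. The two ends of the chord thus have equal velocities along it and opposite velocities across it. They move at equal speeds, and so the arc between them has constant length $\alpha$.

Conversely, write $\tilde f(s)=f(s+\alpha)$ and $T=\gamma_s$, and suppose that $c=\tilde\gamma-\gamma$ has constant modulus. Then $T$ and $\tilde T$ have the same component along $c$. By convexity they point to opposite sides of $c$, so
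\[
\bar c\,\tilde T=c\,\bar T,\qquad \bar c\,T=c\,\bar{\tilde T}.
\]
Put $f_j=\gamma^j\bar T$ and $E_j(s)=\int_s^{s+\alpha}f_j$. Differentiation shows that
\begin{equation}\label{eq:C}
C_1=E_1-\tfrac12(\gamma+\tilde\gamma)\bar c,\qquad C_2=E_2-\gamma\tilde\gamma\bar c
\end{equation}
are constant. Let $K_s$ be the region bounded by the arc $\gamma([s,s+\alpha])$ and its chord. Green's theorem, applied to $z\,d\bar z$ and $z^2d\bar z$, gives
\begin{equation}\label{eq:moments}
-2i|K_s|=C_1,\qquad -4i\int_{K_s}z\,d\mathrm{Area}=C_2-\tfrac13|c|^2c .
\end{equation}
In particular $|K_s|$ is constant.

Place the origin at the centroid of $K$. Over a full period we then have $\oint f_1=-2i|K|$ and $\oint f_2=0$. Fubini's theorem gives $\oint E_2f_1=\oint E_1\tilde f_2$ and $\oint E_2\tilde f_1=\oint E_1f_2$. Substituting \eqref{eq:C}, we find
\begin{align*}
0&=\oint\bigl(E_2(f_1+\tilde f_1)-E_1(f_2+\tilde f_2)\bigr)\\
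&=2C_2\oint f_1-2C_1\oint f_2+\tfrac12|c|^2\oint(f_2-\tilde f_2)=-4i|K|C_2 .
\end{align*}
So $C_2=0$, and by \eqref{eq:moments} the centroid of $K_s$ is a real multiple of $ic$. Since $c$ takes every direction, $K$ floats.
\end{proof}

\subsection{From Spectral Data to Bodies}
This subsection proves Theorem~\ref{thm:correspondence}.

\medskip\noindent{\bf Reality.}
Let $b_j^0$ be the cycle that runs from $x_0$ to $x_j$ through the upper half of the first sheet, and returns over the same path on the second sheet. It has the same intersection numbers with the $a$-cycles as $b_j$, so differs from $b_j$ by a combination of them. Hence $\oint_{b_j}dp=2n_j$, and $B_{jl}\equiv2\int_{x_0}^{x_j}\omega_l$ modulo $2\pi i$.

The $\omega_l$ have real coefficients, so their integrals from $x_0$ to $x_j$ and to $\bar x_j$ along conjugate paths are conjugate. These integrals differ by half of the $a_j$-period, up to whole $a$-periods. Therefore $\im B_{jl}\equiv\pi\delta_{jl}$ modulo $2\pi$, and the theta series gives
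\[
\overline{\theta(z)}=\theta(\bar z+\pi i\one).
\]
Similarly $v-\bar v$ is an integral down the whole imaginary axis, and equals the sum of the $a$-periods. So $v=\beta+\pi i\one$. As $\theta$ is even,
\begin{equation}\label{eq:real}
\overline{\Theta(\varphi)}=\Theta(\pi\one-\varphi)=\theta(\tfrac12\beta+i\varphi-v).
\end{equation}
The identities \eqref{eq:equivariance} follow from \eqref{eq:kappa} and the first equality in \eqref{eq:real}.

\medskip\noindent{\bf The Baker--Akhiezer function.}
Fix $\varphi$ and put $Z=\frac12\beta+i\varphi$. By regularity, $\theta(Z+is\n)\ne0$ for all real $s$. We use the following standard facts \cite[Chapters 2 and 3]{BBEIM}. The zeros of $\theta(A(\zeta)+Z)$ form a divisor $D$ of degree $N$ on $\Sigma\setminus\{\infty\}$, and $D$ determines $Z$ modulo $2\pi i\Z^N+B\Z^N$. Since $i\n$ is the vector of $b$-periods of $\frac i2dp$, the function
\[
\psi(s,\zeta)=e^{isp(\zeta)/2}\,
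\frac{\theta(A(\zeta)+Z+is\n)\,\theta(Z)}{\theta(A(\zeta)+Z)\,\theta(Z+is\n)}
\]
is single-valued and meromorphic on $\Sigma\setminus\{\infty\}$. Its poles are bounded by $D$, and $\psi=e^{isk/2}(1+O(1/k))$ at $\infty$. Any meromorphic function $f$ on $\Sigma\setminus\{\infty\}$ with poles bounded by $D$, and with $e^{-isk/2}f$ holomorphic at $\infty$, is a multiple of $\psi(s,\cdot)$. Consequently
\begin{equation}\label{eq:Hill}
\psi_{ss}+\bigl(V(s)+\tfrac14x\bigr)\psi=0
\end{equation}
for some function $V$.

We have $\psi(0,\zeta)=1$, and since the $n_j$ are integers, $\psi(s+2\pi,\zeta)=e^{i\pi p(\zeta)}\psi(s,\zeta)$. The Wronskian $W=\psi_s\psi^*-\psi\psi^*_s$ is independent of $s$. Evaluating it at $s=0$ shows that it is odd under $\sigma$, has finite poles bounded by $D+\sigma D$, and is asymptotic to $ik$. Thus
\begin{equation}\label{eq:W}
W=\frac{iy}{\prod_{\zeta\in D}(x-x(\zeta))}.
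\end{equation}

\medskip\noindent{\bf The curve.}
By Definition~\ref{def:regular}(2) and \eqref{eq:real}, neither $o$ nor $\sigma o$ lies in $D$. So $W(o)$ is finite and non-zero. Evaluating at $\zeta=o$, and using $p(0)=1$ and \eqref{eq:real}, we get
\[
\psi^*=e^{-is/2}\,\frac{\overline{\Theta(\varphi+s\n)}\;\Theta(\varphi)}{\Theta(\varphi+s\n)\;\overline{\Theta(\varphi)}},
\qquad\text{so}\qquad|\psi^*|=1 .
\]
Define
\[
\gamma=\frac{\psi}{W\psi^*}\bigg|_{\zeta=o},\qquad\text{so that}\qquad \gamma_s=(\psi^*)^{-2}.
\]
This is a real-analytic curve of unit speed. It is $2\pi$-periodic because $\psi$ and $\psi^*$ both change sign over a period. Its tangent angle is $s+4\arg\Theta(\varphi+s\n)$ up to a constant, so its curvature is $\kappa_\varphi>0$. Since $\re\Theta>0$, the total curvature is $2\pi$. Hence $\gamma$ bounds a body $K$.

\medskip\noindent{\bf Injectivity.}
By \eqref{eq:Hill}, $2V$ is the Schwarzian derivative of $\gamma$, which is $\frac12\kappa^2+i\kappa_s$. For generic $\zeta$, the function $\psi(\cdot,\zeta)$ is the only solution of \eqref{eq:Hill} with multiplier $e^{i\pi p(\zeta)}$ and initial value $1$. So $\kappa_\varphi$ determines the meromorphic function $\psi_s(0,\cdot)$ on $\Sigma$.

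This function has a simple pole at $\infty$, so it is not a function of $x$. On a hyperelliptic curve of genus $N$ it must then have degree at least $N+1$, and its polar divisor is exactly $D+\infty$. Thus $\kappa_\varphi$ determines $D$, and hence $Z$ modulo $2\pi i\Z^N+B\Z^N$. As $\re B$ is definite, it determines $\varphi\in\T^N$.

\medskip\noindent{\bf The chord.}
On the first sheet put $\chi=\frac12\sqrt{x-x_*}\,e^{-ir/2}$. The differential
\[
d\log\chi=\frac{dx}{2(x-x_*)}-\frac i2\,dr
\]
has residues $1$ and $0$ at the two points over $x_*$. Its $a$-periods vanish, and its period over $b_j^0$ is $-ir(x_j)\in2\pi i\Z$. So $\chi$ extends to a holomorphic function on $\Sigma\setminus\{\infty\}$, with
\[
\chi\chi^*=\Lambda:=\tfrac14(x-x_*).
\]
Since $r(0)=0$, we have $\chi(o)=\chi^*(o)$. At $\infty$, $\chi=c_0k\,e^{-i\alpha k/2}(1+O(1/k))$ with $-c_0^2=\frac14$. After changing the sign of $\chi$ if necessary, $c_0=i/2$.

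Let $\Psi(s,\zeta)=\chi(\zeta)\psi(s+\alpha,\zeta)$. The difference $\Psi-\psi_s$ has poles bounded by $D$, and its product with $e^{-isk/2}$ is holomorphic at $\infty$. Hence
\begin{equation}\label{eq:Darboux}
\Psi=\psi_s-w(s)\psi
\end{equation}
for a function $w$ independent of $\zeta$. At $\zeta=o$ we have $\gamma(s+\alpha)=\Psi/(W\Psi^*)$, and so
\begin{equation}\label{eq:c}
c=\gamma(s+\alpha)-\gamma(s)=\frac{1}{\psi^*\Psi^*},\qquad |c|^2=\frac1{|\chi^*|^2}=\frac1\Lambda=-\frac4{x_*}.
\end{equation}
By Lemma~\ref{lem:chord}, $K$ floats.

\medskip\noindent{\bf The density.}
Near $o$, use $x$ as a coordinate and put $H(s)=\psi'_s\psi^*-\psi'\psi^*_s$. By \eqref{eq:Hill}, $H_s=-\frac14\psi\psi^*$. At $o$ this gives
\[
\gamma\bar T=\frac{\psi\psi^*}{W}=-\frac{4H_s}{W}.
\]
The multiplier of $\psi$ gives $H(s+2\pi)-H(s)=i\pi p'W$. Since $\oint\gamma\bar T=-2i|K|$, it follows that $|K|=2\pi p'(0)$.

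Differentiating \eqref{eq:Darboux} gives $\Psi_s=-(V+\frac14x+w_s+w^2)\psi-w\Psi$. The Wronskian of $\Psi$ and $\Psi^*$ is therefore $(V+\frac14x+w_s+w^2)W$. It is also $\chi\chi^*W$, so $\Psi_s=-\Lambda\psi-w\Psi$. Now compute $\Psi'_s\Psi^*-\Psi'\Psi^*_s$ in two ways, first from the definition of $\Psi$, and then from this equation and \eqref{eq:Darboux}:
\[
\Lambda\Bigl(H(s+\alpha)+\frac{\chi'}{\chi}W\Bigr)=\Lambda H(s)-\tfrac14\psi\Psi^* .
\]
By \eqref{eq:c}, $\psi\Psi^*/(\Lambda W)=\gamma\bar c$ at $o$. Hence
\[
E_1=\frac{4\chi'}{\chi}+\gamma\bar c=\tfrac12|c|^2-2ir'(0)+\gamma\bar c=\tfrac12(\gamma+\tilde\gamma)\bar c-2ir'(0).
\]
Comparison with \eqref{eq:C} and \eqref{eq:moments} gives $|K_s|=r'(0)$. This proves \eqref{eq:density}, and completes the proof of Theorem~\ref{thm:correspondence}.\qed

\subsection{The Differential of the Period Map}
Write $X=(x_*,x_0,\mu_1,\epsilon_1,\dots,\mu_N,\epsilon_N)$, and consider the real-analytic map
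\[
\phi(X,\alpha)=\bigl(p(0),p(x_1),\dots,p(x_N);\ r(0),r(x_1),\dots,r(x_N)\bigr)\in\R^{2N+2}.
\]
The solutions near a given solution form a level set of $\phi$.

\begin{lem}\label{lem:differential}
At a regular solution, $\partial\phi/\partial X$ is invertible. The nearby solutions therefore form a real-analytic curve $X(\alpha)$. Along it,
\begin{equation}\label{eq:drho}
\frac{d\rho}{d\alpha}=-\frac{1}{4\pi x_*\,p'(0)^2}>0 .
\end{equation}
In particular every regular solution lies on a branch.
\end{lem}

\begin{proof}
Let $(\dot X,\dot\alpha)$ lie in the kernel of $d\phi$, and let $\dot p,\dot r$ be the corresponding variations at fixed $x$. The periods and residues of $dp$ and $dr$ are stationary. So $\dot p$ and $\dot r$ are single-valued meromorphic functions on $\Sigma$, and they are odd under $\sigma$. Hence
\[
\Xi=\dot r\,p'-\dot p\,r'
\]
is a rational function of $x$. We locate its poles.

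Near a finite branch point $\xi$, the function $p-p(\xi)$ is $\sqrt{x-\xi}$ times a holomorphic function of $x$, and the value $p(\xi)$ is stationary. The same holds for $r$. So
\begin{equation}\label{eq:branch}
\dot p=-\dot\xi\,p'+O(\sqrt{x-\xi}),\qquad \dot r=-\dot\xi\,r'+O(\sqrt{x-\xi}),
\end{equation}
and $\Xi$ is bounded near $\xi$. At $x_*$ it has at most a simple pole. At $\infty$ we have $\dot p=O(1/k)$ and $\dot r=\dot\alpha k+O(1/k)$, so $\Xi\to\dot\alpha/2$. Finally $\dot p(0)=\dot r(0)=0$, so $\Xi(0)=0$. These facts force
\begin{equation}\label{eq:Xi}
\dot r\,p'-\dot p\,r'=\frac{\dot\alpha}{2}\,\frac{x}{x-x_*}.
\end{equation}

Suppose that $\dot\alpha=0$. We may write $\dot p=F/y$ and $\dot r=G/((x-x_*)y)$, where $F,G$ are polynomials and $\deg F\le N$. Then \eqref{eq:Xi} reads
\[
GP=F\bigl(\alpha(x-x_*)P-2Q\bigr).
\]
As $P$ and $Q$ are coprime, $F$ is a constant multiple of $P$. Now $F(0)=0$, whereas $P(0)\ne0$ because $2\pi p'(0)$ is an area. So $F=G=0$.

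By \eqref{eq:branch}, $\dot\xi P(\xi)=\dot\xi Q(\xi)=0$ at each finite branch point, so $\dot\xi=0$. The residue of $\dot r$ over $x_*$ is $\pm i\dot x_*$, so $\dot x_*=0$ as well. Thus $\dot X=0$, and $\partial\phi/\partial X$ is invertible.

Now take $\dot\alpha=1$ and differentiate \eqref{eq:Xi} at $x=0$. This gives $\dot r'p'-\dot p'r'=-1/(2x_*)$ there. Together with \eqref{eq:density}, this is \eqref{eq:drho}.
\end{proof}

\subsection{Raising the Genus}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:differential}, we may parametrise a piece of the given branch analytically as $X(\alpha)$, with $\alpha$ in a compact interval $I$ of positive length. We mark with a hat the objects belonging to the curve
\[
\hat y^2=R(x)\,h^2,\qquad h=\sqrt{(x-\mu)^2+\epsilon},
\]
where $\mu>\mu_N$ and $h\sim x-\mu$ at infinity.

\medskip\noindent{\bf The nodal limit.}
Represent the $a$-cycles by fixed loops, with $a_{N+1}$ a small circle about $\mu$. The linear equations defining $\hat P$ and $\hat Q$ then depend analytically on $(X,\mu,\epsilon)$, including at $\epsilon=0$. They remain non-singular there. Indeed, if $\deg f\le N$ and $f\,dx/((x-\mu)y)$ has vanishing periods on $a_1,\dots,a_{N+1}$, then $f(\mu)=0$, so the differential is holomorphic on $\Sigma$ and hence zero. At $\epsilon=0$ the solutions are
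\begin{equation}\label{eq:nodal}
\hat P=(x-\mu)P,\qquad \hat Q=(x-\mu)Q,\qquad\text{so that}\qquad \hat p=p,\quad\hat q=q .
\end{equation}

The function $\hat p-\hat p(x_{N+1})$ changes sign across the new cut and vanishes at its ends. Hence
\begin{equation}\label{eq:g}
\hat p=\hat p(x_{N+1})+h\,g
\end{equation}
with $g$ holomorphic on a fixed disc about $\mu$. It follows that
\[
\hat p(x_{N+1})=\frac1{2\pi i}\oint_{a_{N+1}}\frac{\hat p\,dx}{h}.
\]
This formula, and Cauchy's formula for $g$, extend both quantities analytically to $\epsilon=0$. There $\hat p(x_{N+1})=p(\mu)$ and $g=(p(x)-p(\mu))/(x-\mu)$. The same reasoning applies to $\hat q$. So $\hat\phi$ extends analytically to $\epsilon=0$, where its components are those of $\phi$ together with $p(\mu)$ and $r(\mu)$.

\medskip\noindent{\bf The two new conditions.}
Near $\infty$, the function $1/p$ is a local coordinate. So $q=\mathcal F(1/p,\alpha)$ along the branch, with $\mathcal F$ analytic near $\{0\}\times I$. For large $n$, the equation $p(\mu)=n$ has a unique large real solution $\mu=\mu(\alpha)$ for each $\alpha\in I$. It satisfies $\mu\sim n^2$ and $p'(\mu)\neq0$. Then
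\[
r(\mu(\alpha))=n\alpha-\mathcal F(1/n,\alpha)
\]
has derivative $n+O(1)$, uniformly on $I$. So for every sufficiently large $n$ it takes a value in $2\pi\Z$, with non-zero derivative, at some interior point $\alpha_0$ of $I$.

Since $\deg Q=N$, the function $q'$ is asymptotic to a non-zero multiple of $x^{-3/2}$. Hence, uniformly on $I$,
\begin{equation}\label{eq:twist}
\frac{p''}{p'}\sim-\frac1{2x},\qquad \frac{q''}{q'}\sim-\frac3{2x}\qquad(x\to\infty).
\end{equation}
We take $n$ so large that $\mu_\circ=\mu(\alpha_0)$ is not a zero of $PQ$, and that the two quotients in \eqref{eq:twist} differ at $\mu_\circ$. From now on $n$ is fixed.

At $\epsilon=0$ we have solved all $2N+4$ periodicity conditions, and their differential in the $2N+4$ unknowns $(X,\mu,\alpha)$ is invertible. Indeed, the old conditions determine $X$ in terms of $\alpha$ by Lemma~\ref{lem:differential}. The condition $p(\mu)=n$ then determines $\mu$, and the last condition has non-zero derivative in $\alpha$. By the implicit function theorem, the solution persists analytically for small $\epsilon$. For $\epsilon>0$ it is a solution of genus $N+1$ with frequencies $(\n,n)$.

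\medskip\noindent{\bf Regularity.}
By \eqref{eq:nodal}, $\hat Q$ has degree $N+1$ for small $\epsilon$. Since $P$ and $Q$ are coprime, the only zeros of $\hat P$ and $\hat Q$ that could coincide are the two near $\mu$. By \eqref{eq:g}, the zero of $\hat P$ solves $(x-\mu)g+h^2g'=0$, and similarly for $\hat Q$. The two zeros are therefore
\[
\mu-\frac\epsilon2\,\frac{p''}{p'}(\mu_\circ)+O(\epsilon^2)
\qquad\text{and}\qquad
\mu-\frac\epsilon2\,\frac{q''}{q'}(\mu_\circ)+O(\epsilon^2),
\]
with the same $\mu=\mu(\epsilon)$ in both. They are distinct for small $\epsilon>0$. This is condition (1) of Definition~\ref{def:regular}.

For the other conditions, keep the cycles $b_1,\dots,b_N$ and let $\epsilon\to0$. The linear equations considered above show that, away from $\mu_\circ$, the differentials $\hat\omega_1,\dots,\hat\omega_N$ converge to those of the genus $N$ curve at $\alpha_0$. The last one, $\hat\omega_{N+1}$, converges to a differential with residues $\pm1$ over $\mu_\circ$. So $\hat v$ and all entries of $\hat B$ but the last diagonal one converge, while $\re\hat B_{N+1,N+1}=\log\epsilon+O(1)$; compare \cite[Chapter III]{Fay}. Only the terms of the theta series whose last index is zero survive in the limit. Thus
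\[
\hat\theta(z,z_{N+1})\longrightarrow\theta(z)
\]
locally uniformly on $\C^{N+1}$, with all derivatives, and the first $N$ components of $\hat\beta$ tend to $\beta$.

Condition (2) of Definition~\ref{def:regular} follows for small $\epsilon$. Since $n$ is fixed, \eqref{eq:kappa} shows that $\hat\kappa_{(\varphi,\varphi_{N+1})}\to\kappa_\varphi$ in $C^\infty$, uniformly on $\T^{N+1}$. This gives condition (3).

\medskip\noindent{\bf Conclusion.}
By \eqref{eq:density} and \eqref{eq:nodal}, the density $\hat\rho$ of the new solution tends to that of the old solution at $\alpha_0$. For small $\epsilon>0$ we therefore have a regular solution with $\hat\rho\in J$ that satisfies \eqref{eq:close} at $\rho=\hat\rho$. By Lemma~\ref{lem:differential} it lies on a branch. By continuity, \eqref{eq:close} holds on a small interval $\hat J$ about $\hat\rho$.
\end{proof}

\subsection{Isolation of the Disc}

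\begin{proof}[Proof of Proposition~\ref{prop:isolated}]
Define $t_0\in(0,\pi)$ by $2t_0-\sin2t_0=2\pi\rho$. It suffices to prove the statement for almost every $t_0$. The operator
\[
(L_t\vartheta)(s)=\int_{-t}^t\sin\tau\;\vartheta(s+\tau)\,d\tau
\]
multiplies $e^{\pm ins}$ by $\pm i\lambda_n(t)$, where $\lambda_1(t)=t-\sin t\cos t>0$ and
\[
\lambda_n(t)=\frac{2(\cos t\sin nt-n\sin t\cos nt)}{n^2-1}\qquad(n\geq2).
\]
The zeros of $\lambda_n$ give the resonance condition found in \cite{Wegner03,Tabachnikov}.

We have $d\lambda_n/dt=2\sin t\sin nt$, so $\lambda_n$ has $n$ intervals of monotonicity in $(0,\pi)$. On a compact subinterval of $(0,\pi)$, the inequality $|\lambda_n|<n^{-3}$ forces $\cos nt=O(1/n)$. For large $n$ it therefore forces $|d\lambda_n/dt|$ to be bounded below, and so it holds on a set of measure $O(n^{-2})$. Each $\lambda_n$ has finitely many zeros. By the Borel--Cantelli lemma, $\inf_n n^3|\lambda_n(t_0)|>0$ for almost every $t_0$. For such $t_0$, every periodic function $\vartheta$ of mean zero satisfies
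\begin{equation}\label{eq:lower}
\|\vartheta\|_{L^2}\le C\,\|L_{t_0}\vartheta-b\|_{H^3}\qquad\text{for every constant }b.
\end{equation}
Here and below, $C$ depends only on $t_0$.

Let $K$ float at density $\rho$, with $\|\kappa-1\|_{C^2}$ small. After a rotation its tangent angle is $s+\vartheta(s)$, where $\vartheta$ has mean zero and is small in $C^3$. Take $\alpha=2t$ as in Lemma~\ref{lem:chord}. The fraction of the area that is cut off equals $(2t-\sin2t)/2\pi+O(\|\vartheta\|_{L^2})$, so $|t-t_0|\le C\|\vartheta\|_{L^2}$.

Write $\gamma(s+t)-\gamma(s-t)=e^{is}(2\sin t+u(s))$, where
\[
u(s)=\int_{-t}^te^{i\tau}\bigl(e^{i\vartheta(s+\tau)}-1\bigr)\,d\tau .
\]
The chord has constant length, so $4\sin t\,\re u+|u|^2$ is constant. Thus for some constant $b$,
\[
L_{t_0}\vartheta-b=(L_{t_0}-L_t)\vartheta
+\re\int_{-t}^te^{i\tau}\bigl(e^{i\vartheta}-1-i\vartheta\bigr)(s+\tau)\,d\tau+\frac{|u|^2}{4\sin t}.
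\]
Each term on the right has $H^3$-norm at most $C\|\vartheta\|_{L^2}\|\vartheta\|_{C^3}$. For the first term this follows from the bound on $|t-t_0|$. For the other two it follows from Leibniz's rule and the Gagliardo--Nirenberg inequality
\[
\|\partial_s^jf\;\partial_s^lf\|_{L^2}\le C\|f\|_{L^2}\|f\|_{C^3}\qquad(j+l\le3),
\]
applied to $f=\vartheta$ and $f=u$.

Now \eqref{eq:lower} gives $\|\vartheta\|_{L^2}\le C\|\vartheta\|_{L^2}\|\vartheta\|_{C^3}$. If $\|\kappa-1\|_{C^2}$ is small enough, then $\vartheta=0$ and $K$ is a disc.
\end{proof}

\end{document}
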